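# The price of exactness: optimal separations for exact quantum query complexity

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct total Boolean functions whose exact quantum query complexity is nearly the fourth power of their bounded-error quantum query complexity: $Q_E\ge Q^{4-o(1)}$. The largest gap previously known was the quadratic one given by Grover search. We also construct total functions on which a classical zero-error algorithm is quadratically faster than every exact quantum algorithm: $Q_E=\widetilde\Omega(R_0^2)$. The previous exponent was $1.3267\ldots$, from the NAND tree. Both new exponents are optimal.

The proofs use a lower-bound method specific to exact algorithms. We show that such an algorithm remains correct when part of its input is replaced by a sum-of-squares pseudo-solution to an unsatisfiable system of linear equations.

## 1. Introduction

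Let $D,R_0,R,Q_E,Q$ denote deterministic, zero-error randomized (expected cost), bounded-error randomized, exact quantum, and bounded-error quantum query complexity. An exact quantum algorithm makes a fixed number of queries and is correct with probability one.

How much can an algorithm for a total function gain by taking chances? Building on the pointer function of Göös, Pitassi and Watson [GPW], Ambainis et al. [ABB+] obtained $D=\widetilde\Omega(R_0^2)$ and $D=\widetilde\Omega(Q^4)$. Radhakrishnan and Sanyal [RS] showed that the unmodified pointer function cannot give the first of these separations. Both are optimal, because every total function satisfies [BdW, ABKRT]

$$Q_E\le D\le R_0^2,\qquad Q_E\le D=O(Q^4). \tag{1}$$

These separations leave open whether quantum interference can remove the element of chance more cheaply than classical derandomization can. We show that in the worst case it cannot.

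**Theorem 1.** For infinitely many $n$ there is a total Boolean function $F$ with
$$Q(F)\le n^{1/2+o(1)}\qquad\text{and}\qquad Q_E(F)\ge n^{2-o(1)}.$$
In particular, $Q_E(F)\ge Q(F)^{4-o(1)}$.

**Theorem 2.** For infinitely many $n$ there is a total Boolean function $F$ with
$$R_0(F)=\widetilde O(n)\qquad\text{and}\qquad Q_E(F)=\widetilde\Omega(n^2).$$

Tildes hide polylogarithmic factors. By (1), both theorems have optimal exponents.

### Previous results

The table lists separation exponents. The earlier separations are those recorded in [ABK, Table 2], and to our knowledge they have not been improved since.

| Comparison | Previous separation | This paper | Upper bound |
|---|---|---|---|
| $Q_E$ versus $Q$ | $2$ (OR [BBC+]) | $\mathbf 4$ | $4$ [ABKRT] |
| $Q_E$ versus $R_0$ | $1.3267\ldots$ (NAND tree [SW]) | $\mathbf 2$ | $2$ [BdW] |
| $Q_E$ versus $R$ | $1.3267\ldots$ (NAND tree) | $\mathbf 2$ | $2.943$ [Kot] |

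Quartic separations from $Q$ were recently obtained for $R$ [OAI] and for certificate complexity [AIK, BK]. Neither measure is a lower bound on $Q_E$, and the function of [AIK] has $Q_E=\widetilde\Theta(Q^2)$. In the direction opposite to Theorem 2, there are total functions with $R\ge Q_E^{2-o(1)}$ [CKM+, Ye]. Thus each of $R$ and $Q_E$ can be nearly the square of the other.

The standard lower bounds on $Q_E(F)$ are $\deg(F)/2$ and $Q(F)$. Since $\deg(F)=O(Q(F)^2)$ [ABKRT], neither can prove a superquadratic gap between $Q_E$ and $Q$. Iterating a fixed gadget cannot do so either, because the growth rate of $Q_E$ under iteration is the maximum of the gadget's degree and its adversary bound [CKM+].

### The idea

We start from a cheat-sheet function $G$ in the sense of Aaronson, Ben-David and Kothari [ABK]. At most one cell of a large array holds a valid proof. Checking a cell takes about $n$ queries, but finding the right cell takes about $n^2$.

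We then add hints. The cells become the leaves of a binary tree. Each node carries about $n$ random sparse linear equations in a shared string $u$ of about $n^2$ bits. A cell now counts only if $u$ satisfies all equations on its path.

Any actual string $u$ comes close to satisfying only $O(n)$ nodes. Sampling therefore prunes the tree to size $O(n)$, and a quantum algorithm searches what remains in about $\sqrt n$ queries.

However, the system has a pseudo-solution of degree about $n^2$ that satisfies every equation at once. We can run an exact algorithm on this pseudo-solution, where the hints say nothing, and the algorithm must still be correct. It therefore solves $G$ without hints.

## 2. Preliminaries

A quantum query to $x$ multiplies the basis state $|i\rangle$ of an index register by $(-1)^{x_i}$. There is a dummy index with $x_0=0$. An algorithm alternates queries with fixed unitaries and ends with a projective measurement $\{\Pi_0,\Pi_1\}$. It computes $f$ exactly if its final state $\psi(x)$ satisfies $\Pi_{1-f(x)}\psi(x)=0$ for every $x$.

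We use Grover search and error reduction freely. A bit computed by a decision tree of depth $t$ can be queried coherently with $O(t)$ queries. Logarithms are base two.

We need three published results.

**Fact A (adversary bound [HLS, Rei, LMR+]).** The general adversary bound satisfies $Q(f)=\Theta(\mathrm{Adv}(f))$. For total Boolean functions, $\mathrm{Adv}(f\circ g)=\mathrm{Adv}(f)\mathrm{Adv}(g)$.

Moreover, let $f$ be a partial Boolean function. Suppose real numbers $\alpha_{x,i}$ satisfy $\sum_i\alpha_{x,i}^2\le A_{f(x)}$ for all $x$ in its domain, and
$$\sum_{i:\,x_i\ne y_i}\alpha_{x,i}\alpha_{y,i}=1\qquad\text{whenever } f(x)=1,\ f(y)=0.$$
Then $Q(f)=O(\sqrt{A_0A_1})$.

**Fact B (strong direct product theorem [LR]).** There is an absolute constant $c>0$ with the following property. Let $\varphi$ be a Boolean function and $h\ge1$. A quantum algorithm that outputs $(\varphi(y_1),\dots,\varphi(y_h))$ with probability at least $(3/4)^{h/2}$ on every input makes at least $c\,h\,Q(\varphi)$ queries.

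**Fact C ($k$-sum [BS], with logarithmic $k$ as in [ABK]).** For every large $m$ there is a total Boolean function on $m$ bits that has quantum query complexity $\widetilde\Omega(m)$ and a DNF of width $(\log m)^{O(1)}$.

## 3. The construction

### 3.1 Refereed proofs

**Definition.** A *refereed proof system* for a total Boolean function $\varphi$ consists of two total Boolean functions $W_0(y,\pi)$ and $W_1(y,\pi)$, where $\pi$ is a bit string of fixed length, and a deterministic query algorithm called the *referee*. We require:

1. For every $y$ there is a $\pi$ with $W_{\varphi(y)}(y,\pi)=1$.
2. On every input $(y,\pi_0,\pi_1)$, the referee outputs a bit $b$ with $W_b(y,\pi_b)=0$.

Write $r$ for the referee's worst-case number of queries, and put
$$v_D=\max_b D(W_b),\qquad v_Q=\max_b Q(W_b).$$

The two conditions imply soundness: if $W_b(y,\pi)=1$, then $\varphi(y)=b$. Otherwise both values would have valid proofs and the referee would have no legal output. They also imply $r\ge1$ when $\varphi$ is nonconstant.

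Both main theorems follow from one general statement.

**Theorem 3.** Let $\varphi$ have a refereed proof system with costs $r,v_D,v_Q$, and let $q=Q(\varphi)$ be sufficiently large. Then there is a total Boolean function $F$ with
$$Q_E(F)=\Omega(q),\qquad R_0(F)=\widetilde O(r\sqrt q+v_D),\qquad Q(F)=\widetilde O(rq^{1/4}+v_Q),$$
where the tildes hide factors $(\log q)^{O(1)}$.

We prove Theorem 3 in Sections 3–5 and apply it in Section 6. Fix the parameters
$$h=\lceil15\log q\rceil,\qquad w=\lceil\sqrt q\rceil,\qquad k=h+3+\lceil\log w\rceil,$$
$$\rho=\lceil q/k\rceil,\qquad N=256k\rho,\qquad L=\lceil16N/w\rceil.$$
Then $h,k=O(\log q)$, $N=\Theta(q)$ and $L=O(\sqrt q)$. For large $q$,
$$hw\le\rho\qquad\text{and}\qquad w\ge16(h+1). \tag{2}$$

### 3.2 A tree of equations

The *nodes* are the nonempty binary strings of length at most $h$. They form a binary tree below an unlabelled root, and there are fewer than $2^{h+1}$ of them. The leaves $a\in\{0,1\}^h$ are called *addresses*.

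Each node carries $w$ linear equations over $\mathbb F_2$ in variables $u_1,\dots,u_N$. Each equation involves $k$ variables.

Identify subsets of $[N]$ with vectors in $\mathbb F_2^N$. For a set $I$ of equations, let $\partial I\subseteq[N]$ be the sum of their left-hand sides and $\beta(I)\in\mathbb F_2$ the sum of their right-hand sides. Both maps are additive under symmetric difference.

**Lemma 4.** The equations can be chosen so that:

- **(X1)** Every set $I$ of at most $\rho$ equations has $|\partial I|\ge k|I|/2$.
- **(X2)** For every $u\in\mathbb F_2^N$, there are at most $L$ nodes at which $u$ satisfies at least $3w/4$ equations.

*Proof.* Split the variables into $k$ groups of size $256\rho$. For each equation, independently choose one uniform variable from each group and a uniform right-hand side.

Fix a set $I$ of $t$ equations, where $1\le t\le\rho$, and expose its $kt$ variable choices in order. Conditioned on the past, each choice repeats an earlier variable with probability at most $t/(256\rho)\le2^{-8}$. If there are $j$ repeats, then at least $kt-2j$ variables occur exactly once. So $|\partial I|<kt/2$ requires more than $kt/4$ repeats, which has probability at most
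$$2^{kt}(2^{-8})^{kt/4}=2^{-kt}.$$
There are at most $2^{h+1}w\le2^k/4$ equations in total. Hence (X1) fails with probability at most $\sum_{t\ge1}4^{-t}=1/3$.

For a fixed $u$, the equations hold independently with probability $1/2$. By Hoeffding's inequality, a given node has at least $3w/4$ satisfied equations with probability at most $e^{-w/8}$. Take a union bound over $u$ and over sets of $L$ nodes. By (2), condition (X2) fails with probability at most
$$2^N\big(2^{h+1}e^{-w/8}\big)^L\le2^Ne^{-wL/16}\le(2/e)^N<1/3.$$
So some choice satisfies both conditions. ∎

Fix such a system. It is part of the definition of $F$, not part of the input. For an address $a$, let $H_a(u)=1$ if $u$ satisfies all $hw$ equations at the nonempty prefixes of $a$, and let $H_a(u)=0$ otherwise.

### 3.3 The function

The input is a pair $(u,z)$ with $u\in\{0,1\}^N$. The string $z$ consists of:

- $h$ inputs $y_1,\dots,y_h$ to $\varphi$;
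- for each address $a$, a *cell* holding a flag bit $c_a$ and proofs $\pi_{a,1},\dots,\pi_{a,h}$.

Define
$$V_a(z)=c_a\wedge\bigwedge_{j=1}^hW_{a_j}(y_j,\pi_{a,j}),$$
$$G(z)=\bigvee_aV_a(z),\qquad F(u,z)=\bigvee_a\big(H_a(u)\wedge V_a(z)\big).$$
These are total functions.

Two distinct addresses can be compared in a *duel*. Let $j$ be the first position where they differ, and name them $a,a'$ so that $a_j=0$ and $a'_j=1$. Run the referee on $(y_j,\pi_{a,j},\pi_{a',j})$. If it outputs $0$, then $a$ loses. Otherwise $a'$ loses.

A duel costs at most $r$ queries, and its outcome depends only on $z$ and the unordered pair. The loser always has $V=0$. Hence **an address with $V_a(z)=1$ wins every duel**, and there is at most one such address.

## 4. The lower bound

### 4.1 Exact algorithms cannot use the hints

**Lemma 5.** If an exact quantum algorithm computes $F$ with $T\le k\rho/8$ queries, then an exact quantum algorithm computes $G$ with $T$ queries.

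*Proof.* Let $\mathcal B=\{S\subseteq[N]:|S|\le T\}$, and write $\chi_S(u)=(-1)^{\sum_{i\in S}u_i}$.

**Step 1: vectors for the pseudo-solution.** This step is the construction of Grigoriev [Gri] and Schoenebeck [Sch].

For $S,S'\in\mathcal B$, write $S\sim S'$ if $S+S'=\partial I$ for some set $I$ of at most $\rho$ equations. By (X1), any such $I$ satisfies
$$|I|\le\frac{2|S+S'|}{k}\le\frac{4T}{k}\le\frac\rho2.$$

This $I$ is unique. Indeed, the symmetric difference of two choices has size at most $\rho$ and is mapped to zero by $\partial$, so it is empty by (X1). Denote the set by $I(S,S')$.

If $S\sim S'\sim S''$, then $I(S,S')\,\triangle\,I(S',S'')$ has size at most $\rho$. It follows that $S\sim S''$ and
$$I(S,S'')=I(S,S')\,\triangle\,I(S',S'').$$
Thus $\sim$ is an equivalence relation.

Choose a representative $\bar S$ for each class, and let $\mathcal H$ be a Hilbert space with orthonormal basis indexed by the representatives. Put
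$$e_S=(-1)^{\beta(I(S,\bar S))}\,|\bar S\rangle.$$
Then, for $S,S'\in\mathcal B$,
$$e_S=(-1)^{\beta(I)}e_{S'}\qquad\text{if }S+S'=\partial I\text{ with }|I|\le\rho. \tag{3}$$
If there is no such $I$, then $e_S\perp e_{S'}$. In particular, $\langle e_S,e_{S'}\rangle$ depends only on $S+S'$.

For each $i\in[N]$, the families $(e_S)_{|S|<T}$ and $(e_{S+\{i\}})_{|S|<T}$ therefore have the same Gram matrix. So there is a unitary $U_i$ on $\mathcal H$ with
$$U_ie_S=e_{S+\{i\}}\qquad\text{for all }|S|<T. \tag{4}$$

**Step 2: evaluating polynomials.** For a vector-valued polynomial $p(u)=\sum_{S\in\mathcal B}p_S\chi_S(u)$, define
$$\Lambda(p)=\sum_{S\in\mathcal B}p_S\otimes e_S.$$
This map is linear and has three properties:

- **(a)** $\Lambda(Mp)=(M\otimes\mathrm{Id})\Lambda(p)$ for every matrix $M$ independent of $u$.
- **(b)** $\Lambda((-1)^{u_i}p)=(\mathrm{Id}\otimes U_i)\Lambda(p)$ if $\deg p<T$.
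- **(c)** If, for some address $a$, the polynomial $p$ vanishes on $X_a=\{u:H_a(u)=1\}$, then $\Lambda(p)=0$.

Property (a) is immediate, and (b) follows from (4).

For (c), let $I_a$ be the set of equations on the path to $a$. By (2), $|I_a|=hw\le\rho$. By (X1), their left-hand sides are linearly independent, so $X_a$ is a nonempty affine subspace.

Partition $\mathcal B$ according to cosets of $\mathcal L=\{\partial I:I\subseteq I_a\}$, and choose a member $S_0$ of each part. Every $S$ in that part equals $S_0+\partial I$ for a unique $I\subseteq I_a$. Put $\sigma_S=(-1)^{\beta(I)}$. Then
$$\chi_S=\sigma_S\chi_{S_0}\ \text{ on }X_a,\qquad e_S=\sigma_Se_{S_0},$$
where the second equality is (3).

A character $\chi_S$ with $S\notin\mathcal L$ has mean zero on $X_a$. So the characters $\chi_{S_0}$ from different parts are orthogonal on $X_a$. Since $p$ vanishes there, $\sum_S\sigma_Sp_S=0$ within each part. That part contributes $(\sum_S\sigma_Sp_S)\otimes e_{S_0}=0$ to $\Lambda(p)$, which proves (c).

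**Step 3: the simulation.** Give the algorithm for $F$ an extra register $\mathcal H$, initially in the state $e_\emptyset$. Keep its fixed unitaries and its final measurement. Replace each query by the following operation:

- if the index register points to $u_i$, apply $U_i$ to $\mathcal H$;
- otherwise, apply the usual phase for the corresponding bit of $z$ or for the dummy index.

This operation is a fixed unitary composed with one query to $z$. We have therefore defined a $T$-query quantum algorithm on input $z$.

Fix $z$, and let $\psi_t(u)$ be the state of the original algorithm after $t$ queries on $(u,z)$. It is a polynomial of degree at most $t$ in $u$. By (a), (b) and induction, the corresponding state of the new algorithm is $\Lambda(\psi_t)$. Let $\psi(u)$ be the original final state.

If $G(z)=0$, then $F(u,z)=0$ for all $u$. Thus $\Pi_1\psi$ is identically zero, and $(\Pi_1\otimes\mathrm{Id})\Lambda(\psi)=0$.

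If $G(z)=1$, choose $a$ with $V_a(z)=1$. Then $F(u,z)=1$ for all $u\in X_a$. By exactness, $\Pi_0\psi$ vanishes on $X_a$. By (a) and (c), $(\Pi_0\otimes\mathrm{Id})\Lambda(\psi)=0$.

In both cases the new algorithm outputs $G(z)$ with certainty. ∎

Exactness enters through property (c). The map $\Lambda$ preserves identities that hold on $X_a$, but it need not preserve inequalities. A small rejection probability on $X_a$ can become large on the pseudo-solution.

### 4.2 The function without hints is hard

The next argument is the cheat-sheet lower bound of [ABK], which uses the hybrid method of [BBBV].

**Lemma 6.** $Q_E(G)=\Omega(q)$.

*Proof.* Take an exact $T$-query algorithm for $G$. We may assume $T\le q$. Fix $y_1,\dots,y_h$ and let $a=(\varphi(y_1),\dots,\varphi(y_h))$.

Let $z^0$ consist of these inputs with all cells zero. Obtain $z^1$ from $z^0$ by setting $c_a=1$ and writing valid proofs in cell $a$. Then $G(z^0)=0$ and $G(z^1)=1$, so the two final states are orthogonal.

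Let $\xi_t$ be the state just before the $t$-th query on $z^0$. Let $M_a$ project onto the indices in cell $a$. Replacing queries to $z^0$ by queries to $z^1$ one at a time gives
$$\sqrt2\le2\sum_{t=1}^T\|M_a\xi_t\|.$$
By Cauchy–Schwarz,
$$\frac1T\sum_{t=1}^T\|M_a\xi_t\|^2\ge\frac1{2T^2}\ge q^{-3}\ge(3/4)^{h/2}.$$
The last step uses $(3/4)^{5/2}<1/2$ and $h\ge15\log q$.

Now choose $t$ uniformly, prepare $\xi_t$, and measure the index register. If the index lies in a cell, output that cell's address. This procedure makes at most $T$ queries to $y_1,\dots,y_h$. On every input it outputs $a$ with probability at least $(3/4)^{h/2}$. Fact B gives $T\ge chq$. ∎

Since $k\rho\ge q$, Lemmas 5 and 6 give
$$Q_E(F)\ge\min\{q/8,\ Q_E(G)\}=\Omega(q).$$

## 5. The algorithms

### 5.1 Pruning the tree

Both algorithms begin by sampling, for every node, $3(h+6)$ of its equations independently and uniformly. This costs no queries. A node *passes* if $u$ satisfies all its sampled equations. Testing one node costs $O(hk)$ queries.

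An address *survives* if all nodes on its path pass. An address with $H_a(u)=1$ always survives.

A node with fewer than $3w/4$ satisfied equations passes with probability at most $(3/4)^{3(h+6)}\le2^{-h-6}$. By (X2) and a union bound, for every $u$,
$$\Pr[\text{at most }L\text{ nodes pass}]\ge31/32. \tag{5}$$

### 5.2 The zero-error classical algorithm

1. Explore the tree from the root, descending only through passing nodes. If more than $L$ passing nodes are found, restart with fresh samples.
2. If no address survives, output $0$. Otherwise, run a knockout tournament of duels among the survivors.
3. For the winner $a$, evaluate and output $H_a(u)\wedge V_a(z)$.

If $F(u,z)=0$, the output is $0$. If $F(u,z)=1$, the witnessing address survives and wins every duel, so the output is $1$. Thus the algorithm never errs.

Each attempt at step 1 tests $O(L)$ nodes. By (5), the expected number of attempts is at most $32/31$. Step 2 uses at most $Lr$ queries, and step 3 uses at most $hwk+1+hv_D$. Therefore
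$$R_0(F)=\widetilde O(r\sqrt q+v_D).$$

### 5.3 The quantum algorithm

We use a form of quantum backtracking [Mon], which has a short proof from Fact A.

**Lemma 7.** Suppose each node is labelled by a bit, and each leaf also has a mark bit. Under the promise that at most $L$ nodes are labelled $1$, one can decide with bounded error and $O(\sqrt{hL})$ quantum queries whether some marked leaf has only $1$-labels on its path.

*Proof.* Regard each mark bit as the label of an extra vertex below its leaf. We must detect an all-$1$ path of $h+1$ vertices.

For a yes-input $x$, let $\alpha_x$ be the indicator vector of one such path. Its squared norm is $h+1$.

For a no-input $y$, let $\alpha_y$ indicate the $0$-labelled vertices that have no $0$-labelled proper ancestor. Each is a child of the root or of one of the at most $L$ nodes labelled $1$. Hence $\|\alpha_y\|^2\le2(L+1)$.

The two supports meet in exactly one vertex, namely the first $0$ of $y$ on the path chosen for $x$. The inputs differ at that vertex. Fact A now applies. ∎

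Fix the samples and suppose that at most $L$ nodes pass. We find the valid cell by random pivoting, in the spirit of quantum minimum finding [DH]. For a set $P$ of addresses, define
$$Z_P=\{a\notin P:\ a\text{ survives and beats every member of }P\}.$$

Start with $P=\emptyset$ and repeat the following $h+5$ times: if $Z_P$ is nonempty, add a uniformly random element of $Z_P$ to $P$. At the end, output $0$ if $P$ is empty. Otherwise, run a knockout tournament on $P$ and output $H_a(u)\wedge V_a(z)$ for its winner $a$.

**Implementing a round.** Choose a uniformly random ordering of all addresses. Find the first member of $Z_P$ in this ordering by binary search. This takes at most $h+1$ tests of the form "does $Z_P$ contain one of the first $t$ addresses?"

Each test is an instance of Lemma 7. A node's label says whether it passes. A leaf is marked if it is among the first $t$ addresses, is not in $P$, and beats every member of $P$. A label costs $O(hk)$ queries and a mark costs $O(hr)$ queries.

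There are $O(h^2)$ tests in total. We repeat each $O(\log h)$ times, so that all answers are correct with probability at least $99/100$.

**Correctness.** Consider the process with error-free tests. For $a\in Z_P$, the set $Z_{P\cup\{a\}}$ consists of the members of $Z_P$ that beat $a$. Every pair has exactly one winner, so this set has average size $(|Z_P|-1)/2$.

After $h+5$ rounds, $\mathbb E|Z_P|\le2^h\cdot2^{-h-5}=1/32$. Hence $Z_P$ is empty with probability at least $31/32$.

If $F(u,z)=1$, the witnessing address remains in $Z_P$ until it is added to $P$. So when $Z_P$ is empty, that address is in $P$ and wins the final tournament. If $F(u,z)=0$, then $H_a\wedge V_a=0$ for every address.

We evaluate the final predicate with error at most $1/100$. Grover search over the $hw$ equations evaluates $H_a$ with $O(k\sqrt{hw})$ queries. Evaluating $V_a$ takes $O(1+hv_Q\log h)$ queries.

Including the failure probability in (5), the total error is at most $2/32+2/100<1/3$. Every subroutine has a fixed query budget, whether or not its promise holds. Thus
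$$Q(F)=\widetilde O(r\sqrt L+\sqrt w+v_Q)=\widetilde O(rq^{1/4}+v_Q).$$
This completes the proof of Theorem 3. ∎

## 6. Proofs of the main theorems

It remains to supply hard functions with cheap referees. Ours are variants of the functions BKK and RecBKK of [ABK].

Let $m$ be large and even. Take the DNF of Fact C on $m/2$ bits, and replace each of the $m$ possible literals by its own variable. The result is a monotone DNF $s$ on $m$ variables, of width $\kappa=(\log m)^{O(1)}$. Substituting the literals back recovers the original function, so $Q(s)=\widetilde\Omega(m)$. We identify the terms of $s$ with subsets of $[m]$.

Define a function on $m^2$ bits by
$$\varphi_m(y^1,\dots,y^m)=s\big(\neg s(y^1),\dots,\neg s(y^m)\big).$$
By Fact A,
$$Q(\varphi_m)=\Theta(Q(s)^2)=\widetilde\Theta(m^2). \tag{6}$$

In the proofs below, objects from a finite set are encoded through a fixed surjection from bit strings onto that set. Every string therefore decodes to a legal object.

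### 6.1 Proof of Theorem 2

A term of $s$ can be named with $O(\kappa\log m)$ bits. We use the following proof system for $\varphi_m$, padding the two kinds of proof to a common length.

- A $1$-proof names a term $J$. The predicate $W_1$ holds if $s(y^i)=0$ for every $i\in J$.
- A $0$-proof is a table with $m$ entries. Entry $i$ is blank or names a term $J_i$. The predicate $W_0$ holds if the nonblank positions meet every term of $s$, and $y^i$ satisfies $J_i$ at every nonblank position $i$.

If $\varphi_m(y)=1$, a satisfied term of the outer DNF is a valid $1$-proof. If $\varphi_m(y)=0$, every term contains an $i$ with $s(y^i)=1$. Naming a satisfied term for each such $i$ gives a valid $0$-proof.

The referee reads $J$ and the table entries at positions in $J$. If all of them are blank, then $W_0$ fails and it outputs $0$. Otherwise it picks a nonblank $i\in J$ and reads $y^i$ on $J_i$. If that term is satisfied, then $W_1$ fails and it outputs $1$. If not, then $W_0$ fails and it outputs $0$.

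Thus $r=O(\kappa^2\log m)$ and $v_D=O(\kappa m\log m)$. By (6) and Theorem 3,
$$R_0(F)=\widetilde O(m),\qquad Q_E(F)=\widetilde\Omega(m^2).$$
Take $n=m$. ∎

For a fixed proof, each predicate above depends on at most $\kappa m$ bits of $y$. By soundness, every input to $\varphi_m$ has a certificate of size at most $C:=\kappa m$.

### 6.2 Proof of Theorem 1

Let $d$ be large, and put $m=2^d$ and $n=m^d$. Let $\varphi$ be the $d$-fold composition of $\varphi_m$ with itself, viewed as a depth-$d$ formula with $\varphi_m$-gates. It has $n^2$ input bits. By (6) and Fact A,
$$n^2\,2^{-O(d\log d)}\le Q(\varphi)\le n^2. \tag{7}$$

A *$b$-certificate* is an assignment to exactly $C$ of the $m^2$ inputs of $\varphi_m$ that forces the value $b$. We list it as $C$ pairs (index, bit). It can be encoded with $O(C\log m)$ bits.

A proof for $\varphi$ contains one string of this length for every sequence in $[C]^t$, for $0\le t<d$. Given a claimed output $b$, each sequence $(j_1,\dots,j_d)\in[C]^d$ defines a *walk*:

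1. Start at the output gate with claim $b$.
2. At step $t$, decode the string at $(j_1,\dots,j_{t-1})$ as a certificate for the current claim. If its $j_t$-th pair is $(i,b')$, move to the $i$-th child with claim $b'$.
3. After $d$ steps the walk is at an input bit. It *succeeds* if that bit equals the current claim.

Let $W_b$ hold when all $C^d$ walks succeed. For $b=\varphi(y)$, we obtain a valid proof by writing, from the top down, certificates that agree with the true gate values.

The referee follows one walk in each of the two proofs, keeping both at the same gate with opposite claims. A $0$-certificate and a $1$-certificate must assign opposite bits to some index, so the referee can always advance both walks to a common child. At the bottom it reads the input bit. One of the two walks fails, and the referee outputs the corresponding side.

A single walk costs $O(dC\log m)=2^{O(d)}$ queries, so $r=2^{O(d)}$. Grover search for a failing walk gives
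$$v_Q\le C^{d/2}\,2^{O(d)}=\sqrt n\;2^{O(d\log d)},$$
since $C=\kappa m$ and $\kappa=d^{O(1)}$.

Theorem 3 and (7) now give
$$Q(F)\le\sqrt n\;2^{O(d\log d)},\qquad Q_E(F)\ge n^2\,2^{-O(d\log d)}.$$
Since $d=\sqrt{\log n}$, we have $2^{O(d\log d)}=n^{o(1)}$. ∎

## 7. Concluding remarks

The predicates $V_a$ are mutually exclusive, so $F=\sum_aH_aV_a$ and $\deg(F)\le hwk+1+hv_D$. The function of Theorem 2 therefore satisfies
$$Q_E(F)=\widetilde\Omega\big(\max\{\deg(F),Q(F)\}^2\big).$$
Degree and the adversary bound together determine the growth rate of $Q_E$ under iteration [CKM+]. For a single function they can both be quadratically too small.

Two related questions are not settled here. A superquadratic gap between $Q_E$ and $R$ would imply one between $D$ and $R$, for which the optimal exponent is only known to lie between $2$ and $2.943$ [Kot]. Also, Lemma 5 does not apply to zero-error quantum algorithms that may answer "don't know", since they could always give that answer on the pseudo-solution. We do not know whether their complexity can also be quartic in $Q$.
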